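\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Mass-critical NLS on star-graphs]{The mass-critical Schr\"odinger equation on star-graphs: global well-posedness and scattering for general couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quintic Schr\"odinger equation on a star-shaped metric graph, with an arbitrary self-adjoint coupling and large data in $L^2$. The defocusing equation is shown to be globally well-posed for all data, and the focusing one below a sharp mass threshold. The solutions scatter whenever the Laplacian has no eigenvalue. The proof rests on a long-time estimate for the time increments of $|u|^2u$, which comes from a smoothing estimate whose weight moves with the mass of the solution.
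\end{abstract}

\maketitle

\section{Introduction}

Consider the quintic Schr\"odinger equation on the real line,
\begin{equation}\label{line}
\ii u_t+u_{xx}=\sigma|u|^4u,\qquad u(0)=u_0\in L^2(\rr),
\end{equation}
which is defocusing for $\sigma=1$ and focusing for $\sigma=-1$. The scaling
\begin{equation}\label{scaling}
u(t,x)\mapsto \lambda^{1/2}u(\lambda^2t,\lambda x)
\end{equation}
preserves both the equation and the mass $\|u\|_{L^2}^2$. The local existence time therefore depends on the shape of $u_0$, and conservation of mass does not produce global solutions as it does for lower powers. The large data problem was solved by Dodson \cite{D1,D2}:
\begin{enumerate}
\item[(D)] If $\sigma=1$, or if $\sigma=-1$ and $\|u_0\|_{L^2}^2<M_\rr:=\sqrt3\,\pi/2$, then the solution of \eqref{line} is global and belongs to $L^6(\rr\times\rr)$.
\end{enumerate}

In this paper we solve the corresponding problem on a star-graph $\G$,
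\begin{equation}\label{nls}
\left\{
\begin{array}{ll}
\ii u_t+\Delta(A,B)u=\sigma|u|^4u, & t\in\rr,\ x\in\G,\\[3pt]
u(0)=u_0\in L^2(\G),
\end{array}\right.
\end{equation}
where $\Delta(A,B)$ is any self-adjoint Laplacian. We prove global well-posedness for all data in the defocusing case, and below the optimal mass in the focusing case. If $-\Delta(A,B)\ge0$ the solutions scatter. The space-time bounds are uniform in the coupling. The case of two edges covers every point interaction on the line.

Grecu and Ignat \cite{GI} obtained dispersive and Strichartz estimates for all couplings, extending \cite{ACFN}, and deduced global well-posedness in $L^2(\G)$ for the nonlinearities $|u|^{p-1}u$ with $1<p<5$. For $p>5$, large data scattering in the energy space was proved for the repulsive $\delta$ potential on the line in \cite{BV,II}, and for Kirchhoff and repulsive $\delta$ couplings on star-graphs in \cite{HIIS}. For $p=5$, global existence of finite energy solutions with $\delta$ couplings follows from the Gagliardo--Nirenberg inequality \cite{CFN}. Ground states were studied in \cite{AST} and blow-up in \cite{HIM,GLR,BGG}. To our knowledge, global existence and scattering for large $L^2$ data had not been established for $p=5$, even for the Kirchhoff coupling of three edges.

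The proof of (D) does not carry over to \eqref{nls}. The vertex destroys Galilean invariance and conservation of momentum. More seriously, as observed in \cite{GI}, the nonlinearity need not preserve the form domain. It may send a function with bounded spectral support to a function of infinite energy, so the Littlewood--Paley analysis of the nonlinearity is lost. We work instead with translations and averages in time, which respect every coupling. Long-time estimates for time increments, combined with time averages, are also used in the recent preprint \cite{IS} on inverse-square potentials. Our main estimate, Proposition \ref{onestep}, is one-dimensional. It shows that the time increments of $|u|^2u$ in $L^2_{t,x}$ contract from one scale to the next, however long the time interval is.

Several other ideas are borrowed. The reduction to a minimal solution follows the scheme of \cite{KM,TVZ,KTV} and uses (D) far from the vertex. The final dichotomy and the flattening of the scale function are due to Dodson \cite{D1,D2}. A Morawetz weight built from the mass density is the idea behind the interaction estimates of \cite{PV}. We also use the commutator argument of \cite{CET}, the localization of \cite{OT}, and a distance familiar from the $p$-Laplacian \cite{DE}.

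Section \ref{s2} fixes the setting and states the results. Section \ref{s3} contains the proofs. We first construct a minimal counterexample, then prove the smoothing and long-time estimates, and use them to exclude it. The mass threshold is discussed last.

\section{Preliminaries and main results}\label{s2}

\subsection{Self-adjoint Laplacians on star-graphs}
The graph $\G$ consists of $n\ge1$ half-lines with a common origin. A function on $\G$ is a map $f:(0,\infty)\to\cc^n$, and $|f|$ is its Euclidean length. We write $\|f\|_p^p=\sum_l\int_0^\infty|f_l|^p$, and $\|u\|_{p,I}$ for the norm of $L^p(I\times\G)$. The nonlinearity in \eqref{nls} stands for $F(u)=(|u_l|^4u_l)_{l=1}^n$. We set $\jb{x}=(1+x^2)^{1/2}$.

Let $H=-\Delta(A,B)$ be the operator $-d^2/dx^2$ with a self-adjoint vertex condition $Af(0)+Bf'(0)=0$. By \cite[Theorems 1.4.4 and 1.4.11]{BK}, these operators are parametrized by a subspace $Y\subset\cc^n$, with orthogonal projection $\Pi$, and a self-adjoint map $\Lambda$ of $Y$:
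\[
D(H)=\{f\in H^2(\G): f(0)\in Y,\ \Pi f'(0)=\Lambda f(0)\}.
\]
On $H^1_Y=\{f\in H^1(\G):f(0)\in Y\}$, the quadratic form and the energy are
\[
q(f)=\|f'\|_2^2+\jb{\Lambda f(0),f(0)},\qquad E(f)=\tfrac12q(f)+\tfrac\sigma6\|f\|_6^6 .
\]
For Kirchhoff and $\delta$ couplings $Y=\cc(1,\dots,1)$. For $\delta'$ couplings of nonzero strength $Y=\cc^n$.

We put $U(t)=\ee^{-\ii tH}$ and $\gamma=\gamma(H)=-\inf\operatorname{spec}H$. Thus $\gamma\ge0$, and $\gamma=0$ if and only if $\Lambda\ge0$. The scaling \eqref{scaling} replaces $\Lambda$ by $\lambda\Lambda$, so it preserves $\gamma|I|$ for time intervals $I$. The time reversal $u\mapsto\bar u(-t)$ replaces the coupling by its complex conjugate.

The critical mass $M(Y)$ is the largest number for which
\begin{equation}\label{GN}
\|f\|_6^6\le 3M(Y)^{-2}\|f\|_2^4\|f'\|_2^2,\qquad f\in H^1_Y .
\end{equation}
Equivalently, it is the infimum of the masses of the functions $f\in H^1_Y$ with $\|f'\|_2^2<\frac13\|f\|_6^6$.

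\subsection{Main results}
A solution of \eqref{nls} on an interval $I$ is a function $u\in C(I,L^2(\G))\cap L^6_{loc}(I,L^6(\G))$ which satisfies Duhamel's formula.

\begin{theorem}\label{t1}
Let $H$ be any self-adjoint Laplacian on $\G$ and let $m>0$. If $\sigma=-1$, assume $m<M(Y)$. For every $u_0\in L^2(\G)$ with $\|u_0\|_2^2\le m$, problem \eqref{nls} has a unique global solution. Its mass is conserved, and for every bounded interval $I$
\begin{equation}\label{bound}
\|u\|_{L^6(I\times\G)}^6\le C\,(1+\gamma|I|).
\end{equation}
The constant depends only on $n$, $m$ and, when $\sigma=-1$, on $M(Y)$.
\end{theorem}

The term $\gamma|I|$ is already present for the linear evolution of the lowest eigenfunction. In the absence of eigenvalues we obtain asymptotic completeness.

\begin{theorem}\label{t2}
In the setting of Theorem \ref{t1}, assume $H\ge0$. Then there are $u_\pm\in L^2(\G)$ such that
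\[
\|u(t)-\ee^{-\ii tH}u_\pm\|_{2}\to0\qquad\text{as }t\to\pm\infty .
\]
The maps $u_0\mapsto u_\pm$ are bijections of the ball $\{\|f\|_2^2\le m\}$.
\end{theorem}

The last result locates the focusing threshold and shows that it is optimal.

\begin{theorem}\label{t3}
\begin{enumerate}[label=(\roman*)]
\item We have $M_\rr/2\le M(Y)\le M_\rr$. Moreover, $M(Y)=M_\rr$ if and only if all diagonal entries of $\Pi$ are at most $1/2$.
\item Let $\sigma=-1$ and $m>M(Y)$. Then the conclusion of Theorem \ref{t1} fails for every $\Lambda$. If $H\ge0$, some solution of mass less than $m$ blows up in finite time.
\end{enumerate}
\end{theorem}

For instance, for Kirchhoff and repulsive $\delta$ couplings with $n\ge2$, all defocusing solutions scatter, and so do all focusing solutions of mass less than $\sqrt3\,\pi/2$. We do not treat the mass $M(Y)$ itself, nor the asymptotic behavior when $\gamma>0$.

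\section{Proofs of the main results}\label{s3}

All implicit constants are independent of the coupling.

\subsection{The linear flow and the local theory}
Choose an orthonormal basis $(e_l)$ of $\cc^n$ made of eigenvectors of $\Lambda$ and of vectors of $Y^\perp$. In this basis $H$ is a direct sum of half-line Laplacians with conditions $f'(0)=\kappa_lf(0)$, where $\kappa_l\in(-\infty,\infty]$ and $\infty$ means Dirichlet. Each $\kappa_l<0$ gives the eigenvalue $-\kappa_l^2$, with eigenfunction $\sqrt{2|\kappa_l|}\,\ee^{\kappa_lx}e_l$. The generalized eigenfunctions are $(\ee^{-\ii\xi x}+G(\xi)\ee^{\ii\xi x})e_l$, where
\[
G(\xi)e_l=\frac{\xi-\ii\kappa_l}{\xi+\ii\kappa_l}\,e_l .
\]
Let $P_{ac}$ be the projection on the continuous subspace. For bounded $\psi$, and $f$ extended by zero, we obtain
\begin{equation}\label{ext}
\psi(H)P_{ac}f=\big(\psi(-\partial_x^2)\mathcal Ef\big)\big|_{x>0},\qquad \widehat{\mathcal Ef}(\xi)=\hat f(\xi)+G(\xi)\hat f(-\xi).
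\end{equation}
Each eigenvalue of $G$ is the Fourier transform of a measure of total variation at most $3$. Hence $\mathcal E$ is uniformly bounded on every $L^p$. We record four consequences.

\smallskip
\noindent\textbf{(L1)} If $\gamma|t|\le1$, then $\|U(t)\|_{L^1\to L^\infty}\lesssim|t|^{-1/2}$ and $\|U(t)\|_{L^{6/5}\to L^6}\lesssim|t|^{-1/3}$. These are the estimates of \cite{GI} in a uniform form. If $\gamma|I|\le1$, $t_0\in I$ and $\ii z_t=Hz+f$, they imply
\[
\|z\|_{S(I)}\lesssim\|z(t_0)\|_2+\|f\|_{L^{6/5}_{t,x}+L^1_tL^2_x},\qquad S(I)=L^\infty_tL^2_x\cap L^4_tL^\infty_x .
\]
The norm of $S(I)$ controls those of $L^6_{t,x}$ and $L^5_tL^{10}_x$.

\smallskip
\noindent\textbf{(L2)} If $\psi\in C_c^\infty(0,\infty)$, the kernel of $\psi(H/N^2)$ is $O(N\jb{N(x-y)}^{-5})$. Indeed, $|G^{(r)}(\xi)|\lesssim_r|\xi|^{-r}$ and $x+y\ge|x-y|$.

\smallskip
\noindent\textbf{(L3)} We write $H_k\to H$ if the bases converge and the parameters $\kappa_l$ converge to limits in $[0,\infty]$. Every sequence with $\gamma(H_k)\to0$ has such a subsequence. In this case $\mathcal E_k\to\mathcal E$ strongly and the eigenfunctions tend weakly to zero. Thus $U_k(t)f\to U(t)f$ in $L^2$, uniformly in $t$. By changing the basis in \eqref{GN} we also get $M(Y)\ge\limsup M(Y_k)$.

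\smallskip
\noindent\textbf{(L4)} Let $u_k$ be solutions for $H_k$, bounded in $S(J_k)$, with $\gamma(H_k)\to0$. Then there are functions $Z_k$ on $\rr^2$ such that $\|u_k-Z_k\|_{\infty,J_k}\to0$ and, for any real $x_k,\xi_k$, the sequence
\begin{equation}\label{boost}
z_k(t,y)=\ee^{-\ii\xi_kx+\ii\xi_k^2t}Z_k(t,x),\qquad x=y+x_k+2\xi_kt,
\end{equation}
is precompact in $L^5_{loc}(\rr^2)$.

To see this, let $Z_k$ solve the linear equation on $\rr$ with source $\sigma1_{J_k}\mathcal E_kF(u_k)$ and with value $\mathcal E_ku_k$ at one time of $J_k$. By \eqref{ext}, $Z_k=P_{ac}u_k=u_k+O(\gamma(H_k)^{1/4})$ on $J_k\times\G$. The functions $z_k$ have data bounded in $L^2$ and sources bounded in $L^1_tL^2_x$. By the Strichartz and Kato smoothing estimates they are bounded in $L^6(\rr^2)$ and, locally, in $L^2_tH^{1/2}_x$. The Aubin--Lions--Simon lemma \cite{Si} gives compactness in $L^2_{loc}$, hence in $L^5_{loc}$.

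\smallskip
The usual fixed point argument \cite{Caz,TVZ} needs only (L1). It gives local existence, uniqueness, conservation of mass, and Lipschitz dependence on the data in $S$. A solution continues as long as its $L^6$ norm is finite. When $\gamma|I|\le1$ it also gives the following two facts.

\smallskip
\noindent\textbf{(N1)} If $\|U(t)u_0\|_{6,I}\le\eps$ with $\eps$ small, the solution exists on $I$ and $\|u-U(t)u_0\|_{S(I)}\lesssim\eps^5$. The same holds if $\sigma$ is replaced by a function $\chi(t)\in[-1,1]$.

\smallskip
\noindent\textbf{(N2)} Suppose that $\|\tilde u\|_{6,I}\le L$, and that $\tilde u$ satisfies Duhamel's formula with datum $u_0$ up to an error of $L^6$ norm $\eps\le\eps(L)$. Then the solution with datum $u_0$ exists on $I$, and $\|u-\tilde u\|_{6,I}\le C(L)\eps$.

\smallskip
Finally we state the Morawetz identity. Let $h\in L^\infty_tD(H)\cap W^{1,1}_tL^2$ solve $\ii h_t=Hh+f$. Let $a(t,x)$ be real and odd in $x$, with $a$, $a_t$ and three $x$-derivatives bounded. Set $\mathcal M=\Im\int_0^\infty a\,\bar h\cdot h_x$. Since $a(t,0)=0$, we have $\mathcal M'=\Im\int a_t\bar h\cdot h_x+\Im\int\bar h_t\cdot(2ah_x+a_xh)$. Integration by parts gives
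\begin{equation}\label{mor}
\begin{aligned}
\mathcal M'={}&2\int a_x|h_x|^2+\big(a_x\jb{\Lambda h,h}\big)\big|_{x=0}-\frac12\int a_{xxx}|h|^2\\
&+\Im\int a_t\,\bar h\cdot h_x+\Re\int\bar f\cdot(2ah_x+a_xh).
\end{aligned}
\end{equation}
For $f=\sigma F(h)$ the last term equals $\frac23\sigma\sum_l\int a_x|h_l|^6$.

\subsection{Reduction to a minimal solution}
If $\sigma=1$, let $M_*=\infty$ and let $\mathcal K$ be the set of all couplings. If $\sigma=-1$, let $M_*$ be the critical mass of the given coupling, and let $\mathcal K$ consist of the couplings with $M(Y)\ge M_*$. In this case $M_*\le M_\rr$ by Theorem \ref{t3}(i), whose proof is independent of what follows. The class $\mathcal K$ is stable under scaling, conjugation and the limits in (L3).

Let $L(m)$ be the supremum of $\|u\|_{6,I}$ over all $H\in\mathcal K$, all compact $I$ with $\gamma(H)|I|\le1$, and all solutions on $I$ of mass at most $m$. Our aim is to prove
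\begin{equation}\label{goal}
L(m)<\infty\qquad\text{for all }m<M_* .
\end{equation}
By (N1), $m_c=\sup\{m:L(m)<\infty\}$ is positive. We assume that $m_c<M_*$ and look for a contradiction. From now on constants may depend on $m_c$ and $M_*$.

Given $H_k\to H$, we use two kinds of frames.
\begin{enumerate}
\item[(V)] \emph{The vertex frame:} $\T_k(t)$ is the identity. The limit equation is \eqref{nls} for $H$, and $U_\infty(t)=\ee^{-\ii tH}$.
\item[(E)] \emph{Outgoing frames:} $x_k\to+\infty$, $\xi_k\ge0$, and for $f\in L^2(\rr,\cc^n)$
\[
(\T_k(t)f)(x)=\ee^{\ii\xi_kx-\ii\xi_k^2t}f(x-x_k-2\xi_kt),\qquad x>0 .
\]
The limit equation consists of $n$ copies of \eqref{line}, and $U_\infty(t)=\ee^{\ii t\partial_x^2}$.
\end{enumerate}
Both $\T_k$ and $\T_k^*$ commute with $F$ and are contractions on every $L^p$.

\begin{lem}\label{frames}
Fix a frame, and let $T_k\to\infty$ with $\gamma(H_k)T_k\le1$. Let $\Phi$ solve the limit equation on $[0,T)$, $T\le\infty$, with finite $L^6$ norm.
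\begin{enumerate}[label=(\roman*)]
\item On $[0,\min(T,T_k))$, the function $\T_k\Phi$ satisfies Duhamel's formula for $H_k$ up to an error which tends to zero in $L^6$.
\item Let $T=\infty$. Let $w_k$ be solutions for $H_k$, bounded in $S([0,T_k])$, with $\T_k^*w_k(0)\rightharpoonup0$. Then for large $k$ the solutions with data $\T_k\Phi(0)+w_k(0)$ exist on $[0,T_k]$ and are bounded in $L^6$.
\end{enumerate}
\end{lem}

\begin{proof}
For $f\in L^2$ we have, locally uniformly in $s,t\ge0$,
\begin{equation}\label{inter}
U_k(t-s)\T_k(s)f-\T_k(t)U_\infty(t-s)f\to0\quad\text{in }L^2(\G).
\end{equation}
In case (V) this is (L3). In case (E) we may take $f$ in the Schwartz class. Multiply $U_\infty(t-s)f$ by a smooth cutoff to $|y|<x_k/2$ and apply $\T_k(t)$. The result vanishes near the vertex, because $\xi_kt\ge0$. It solves the linear equation for $H_k$ with a source $O(1/x_k)$ in $L^2$, and \eqref{inter} follows.

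For fixed $s$, the expression in \eqref{inter} also tends to zero in $L^6([s,T_k]\times\G)$. By (L1) it suffices to check this for Schwartz $f$. On bounded time intervals we interpolate with the $L^4_tL^\infty_x$ bound. For large $t$ both terms are $O((t-s)^{-1/3})$ in $L^6_x$. Since $F(\Phi)\in L^1_tL^2_x$, Minkowski's inequality and dominated convergence in $s$ give (i).

For (ii), put $\tilde w_k=\T_k^*w_k$. By (L4), any subsequence has a further subsequence which converges in $L^5_{loc}$ to some $\tilde w\in L^6$. Then $F(\tilde w_k)\rightharpoonup F(\tilde w)$ in $L^{6/5}$. Pairing Duhamel's formula for $w_k$ with $\T_k(t)f$ and using \eqref{inter}, we find
\[
\jb{\tilde w_k(t),f}=\jb{\tilde w_k(0),U_\infty(-t)f}-\ii\sigma\int_0^t\jb{F(\tilde w_k(s)),U_\infty(s-t)f}\,ds+o(1).
\]
So $\tilde w$ solves the limit equation with zero datum, and $\tilde w=0$. Consequently
\[
\|F(\T_k\Phi+w_k)-F(\T_k\Phi)-F(w_k)\|_{L^{6/5}_{t,x}}\lesssim\big\||\Phi|\,|\tilde w_k|\big\|_{L^3_{t,x}}\to0 .
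\]
We conclude by applying (N2) to $\T_k\Phi+w_k$.
\end{proof}

Fix $\eta>0$ so small that $\|u\|_{6,J}=\eta$ implies $\|u-U(t-t_0)u(t_0)\|_{6,J}\le\eta/2$, whenever $t_0\in J$ and $\gamma|J|\le1$. We call a solution \emph{minimal} if its coupling is nonnegative and lies in $\mathcal K$, its mass is $m_c$, and its $L^6$ norm is infinite near both ends of its lifespan.

\begin{prop}\label{PS}
Let $u_k$ be solutions for $H_k\in\mathcal K$ on compact intervals $I_k\supset[0,1]$, with
\[
\gamma(H_k)|I_k|\le1,\quad\gamma(H_k)\to0,\quad\limsup\|u_k(0)\|_2^2\le m_c,\quad\|u_k\|_{6,[0,1]}=\eta .
\]
Assume that the $L^6$ norms on both components of $I_k\setminus[0,1]$ tend to infinity. Then a subsequence converges to a minimal solution whose lifespan contains $[0,1]$. The convergence holds in $C_tL^2_x\cap L^6_{t,x}$ on compact subintervals of that lifespan.
\end{prop}

\begin{proof}
We pass to subsequences without mention.

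\textbf{Step I. Concentration.} By the choice of $\eta$ and \eqref{ext}, some component $f_k$ of $\mathcal E_ku_k(0)$ satisfies
\[
\int_0^1\!\int_0^\infty|\ee^{\ii t\partial_x^2}f_k|\,|u_k|^5\gtrsim\eta^6 ,
\]
since the eigenfunctions contribute $O(\gamma(H_k)^{1/6})$. We apply the profile decomposition on the line \cite{CK,BeV}. It states that, up to a remainder whose $L^6(\rr^2)$ norm is eventually as small as we wish, $\ee^{\ii t\partial_x^2}f_k$ is a finite sum of fixed free waves, each moved by a sequence of space-time translations, dilations, boosts and phases. One of these waves contributes a fixed amount to the integral. We approximate it in $L^6$ by a bounded function of compact support.

After a time translation and a dilation of $u_k$, which turn $[0,1]$ into an interval $J_k$, we obtain a bounded set $\mathcal B\subset\rr^2$ and lines $X_k(t)=x_k+2\xi_kt$ such that
\begin{equation}\label{conc}
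\int_{J_k}\int_0^\infty1_{\mathcal B}(t,x-X_k(t))\,|u_k|^5\,dx\,dt\ge c>0 .
\end{equation}
H\"older's inequality shows that $|J_k|$ is bounded below. Since $\gamma(H_k)|J_k|\to0$, the rescaled operators satisfy $H_k\to H\ge0$, with $H\in\mathcal K$.

\textbf{Step II. A nonzero weak limit.} If $(x_k,\xi_k)$ is bounded, we enlarge $\mathcal B$ and take $x_k=\xi_k=0$. Otherwise we may assume that $X_k(t)$ tends to $+\infty$ or $-\infty$ for every $t$, with at most one exception. We may also assume that the endpoints of $J_k$ converge in $[-\infty,\infty]$. By (L4), the functions \eqref{boost} converge to some $z$ in $L^5_{loc}(\rr^2)$, and $z_k(t)\to z(t)$ in $L^2_{loc}(\rr)$ for almost every $t$.

By \eqref{conc}, one such time $t$ belongs to $J_k$ for all large $k$ and has one of the following properties. Either $X_k\equiv0$ and $z(t)\not\equiv0$ on $(0,\infty)$, or $X_k(t)\to+\infty$ and $z(t)\ne0$. We move this time to the origin. In the second case we arrange $\xi_k\ge0$ by reversing time if necessary, which the hypotheses allow. We have found a frame in which
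\[
\T_k^*u_k(0)\rightharpoonup\phi\ne0 .
\]

\textbf{Step III. Compactness.} The remainder $r_k=u_k(0)-\T_k\phi$ satisfies $\T_k^*r_k\rightharpoonup0$ and $\limsup\|r_k\|_2^2\le m_c-\|\phi\|_2^2$. Choose $T_k\ge\max I_k$ as in Lemma \ref{frames}. By the definition of $m_c$, the solutions with data $r_k$ are bounded in $S([0,T_k])$.

Let $\Phi$ be the maximal solution of the limit equation with datum $\phi$. If it had finite $L^6$ norm for positive times, Lemma \ref{frames}(ii) would bound $u_k$ in $L^6$ on $I_k\cap[0,\infty)$, contrary to the hypothesis. By (D), the frame is therefore (V). In that frame the same argument applies to negative times. Thus $\Phi$ has infinite norm in both directions, which forces $\|\phi\|_2^2=m_c$. So $\Phi$ is minimal and $r_k\to0$.

By Lemma \ref{frames}(i) and (N2), $u_k\to\Phi$ in $L^6$ on compact subintervals of the lifespan. Duhamel's formula and (L3) give convergence in $C_tL^2_x$. Since $0\in J_k$ and $\|u_k\|_{6,J_k}=\eta$, the intervals $J_k$ converge to a nondegenerate compact subinterval of the lifespan. The translations and dilations used above therefore converge, and we may undo them.
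\end{proof}

\begin{cor}\label{critical}
There are a nonnegative $H\in\mathcal K$, a solution $u$ of mass $m_c$ on $[0,\infty)$, and intervals $J_j=[t_j,t_{j+1}]$, $t_0=0$, such that
\[
\|u\|_{6,J_j}=\eta,\qquad N_j:=|J_j|^{-1/2}\le1,\qquad N_{j+1}\sim N_j ,
\]
and the set $\{N_j^{-1/2}u(t,\cdot/N_j):j\ge0,\ t\in J_j\}$ is precompact in $L^2(\G)$.
\end{cor}

\begin{proof}
Take solutions as in the definition of $L(m_c+1/k)$ whose norms tend to infinity. Cut their intervals into pieces of norm $\eta$, and rescale the shortest piece of the middle third to $[0,1]$. Then $\gamma(H_k)\to0$, and Proposition \ref{PS} yields a minimal solution.

Cut the lifespan of any minimal solution into consecutive intervals $J_j$, $j\in\mathbb Z$, of norm $\eta$. Proposition \ref{PS} applies to any sequence of these intervals, rescaled to $[0,1]$. This gives the precompactness and $N_{j+1}\sim N_j$. If $\sup_{j\ge0}N_j<\infty$, we finish by scaling. Otherwise choose $j_k\to\infty$ with $N_{j_k}=\max_{0\le j\le j_k}N_j$. The limit along $J_{j_k}$ is a minimal solution with $N_j\le1$ for all $j\le0$, and we reverse time.
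\end{proof}

We fix this $H$ and this $u$. In the rest of the argument by contradiction, constants may depend on $u$.

\subsection{A smoothing estimate with a moving weight}
The next lemma says that fast waves cross a slowly moving distribution of finite mass only once.

\begin{lem}\label{smooth}
Let $H\ge0$. Let $\rho>0$ be smooth on $\rr^2$ and even in $x$, and put $a=\int_0^x\rho$. Assume, for some function $e(t)\ge0$,
\begin{gather}
\rho+|a|+|a_t|\lesssim1,\qquad|\rho_x|+|\rho_{xx}|\lesssim\rho,\qquad\rho(t,x)\lesssim\jb{x-y}^2\rho(t,y),\label{w1}\\
|a_t|\lesssim\rho+e(t).\label{w2}
\end{gather}
There is $\psi\in C_c^\infty(\rr)$, depending only on the constants above, such that $P=1-\psi(H)$ has the following property. If $\int_Ie\le1$, $t_0\in I$ and $\ii z_t=Hz+\rho^{1/2}f_1+f_2$, then
\[
\|Pz\|_{6,I}+\|\rho^{1/2}Pz\|_{2,I}\lesssim\|z(t_0)\|_2+\|f_1\|_{2,I}+\|f_2\|_{6/5,I}.
\]
\end{lem}

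\begin{proof}
We may assume that $I$ is bounded. Choose $\psi$ so that $P=\sum_{N\ge N_*}P_N$ is a smooth dyadic decomposition in $\sqrt H$, where $N_*$ is a large constant. Let $\tilde P_N$ be a slightly wider cutoff, with $\tilde P_NP_N=P_N$. Put $r=\rho^{1/2}$. By (L2) and \eqref{w1}, the operators $r^{-1}P_Nr$ and $N[r,\tilde P_N]r^{-1}$ are uniformly bounded on $L^2(\G)$.

Suppose first that $f_2=0$. Let $h=P_Nz$ and
\[
Q(t)=\int\rho|h_x|^2+\big(\rho\jb{\Lambda h,h}\big)\big|_{x=0},\qquad X^2=\int_IQ,\qquad X_0=\sup_I\|h\|_2 .
\]
Since $(1-\tilde P_N)rh=[r,\tilde P_N]h$, for large $N$ we have
\[
N^2\|rh\|_2^2\lesssim N^2\|\tilde P_Nrh\|_2^2\lesssim q(rh)\lesssim Q+\|rh\|_2^2 .
\]
Hence $\|rh\|_{2,I}\lesssim X/N$. We also have $\|h_x\|_2\lesssim N\|h\|_2$. Integrate \eqref{mor} over $I$, with $f=P_N(rf_1)$, and use \eqref{w2}. Together with the identity for $\frac d{dt}\|h\|_2^2$, this gives
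\[
X^2\lesssim NX_0^2+N^{-1}X^2+\|f_1\|_{2,I}X,\qquad X_0^2\lesssim\|z(t_0)\|_2^2+N^{-1}\|f_1\|_{2,I}X .
\]
For $N_*$ large it follows that $\|rh\|_{2,I}\lesssim N^{-1/2}(\|z(t_0)\|_2+\|f_1\|_{2,I})$. Summing in $N$ proves the weighted estimate when $f_2=0$.

In particular $rPU(t)$ maps $L^2_x$ to $L^2_{t,x}$, while $PU(t)$ maps $L^2_x$ to $L^6_{t,x}$. We compose these maps and $U(t)$ with their adjoints. The Christ--Kiselev lemma \cite{ChK} allows us to restrict the resulting integrals to $s<t$, or to $s>t$, whenever the time exponent strictly increases. This gives the three remaining estimates, whose exponents are $2\to6$, $6/5\to2$ and $6/5\to6$.
\end{proof}

\subsection{The long-time estimate}
We write $v_s(t)=v(t+s)$; the subscripts $t$ and $x$ still denote derivatives. For $a,b,z\in\cc^n$ set
\[
d(a,b)=\big||a|^2a-|b|^2b\big|^2,\qquad W_a(z)=|a|^4|z|^2+|z|^6 .
\]
Then $d^{1/2}$ is a distance, $W_a$ is convex, and
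\[
d(a,b)\sim(|a|+|b|)^4|a-b|^2\sim W_a(b-a).
\]
For $v\in L^6(\rr\times\G)$ define
\[
\mu_v(\tau)=\frac1\tau\int_0^\tau\iint d(v,v_s)\,dx\,dt\,ds .
\]
The function $\omega(s)=(\iint d(v,v_s))^{1/2}$ is even and subadditive. Averaging $\omega(s)\le\omega(r)+\omega(s-r)$ over $r\in[0,\tau]$ gives $\omega\le3\mu_v(\tau)^{1/2}$ on $[0,\tau]$. Therefore
\begin{equation}\label{subadd}
\iint d(v,v_s)\lesssim\jb{s/\tau}^2\mu_v(\tau),\qquad s\in\rr .
\end{equation}

We say that a function $f$ of mass $m_c$ is \emph{$(\eps,\tau)$-slow} if $\|1_{(\eps^6/\tau,\infty)}(H)f\|_2\le\eps$. This property is preserved by $U(t)$ and by decreasing $\tau$. The low frequency part of $U(t)f$ is $O(\eps^{3/2}\tau^{-1/4})$ in $L^\infty$. By (N1), a solution $v$ which is $(\eps,\tau)$-slow at time $t$, with $\eps$ small, satisfies on $[t-\tau,t+\tau]$
\begin{equation}\label{slow}
\|v\|_{L^6_{t,x}\cap L^5_tL^{10}_x\cap L^4_tL^\infty_x}+\|v-v(t)\|_{L^\infty_tL^2_x}\lesssim\eps .
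\end{equation}
The precompact set of Corollary \ref{critical} can be approximated by finitely many smooth functions supported away from the vertex. Hence for each $\eps>0$ there is $\delta(\eps)\in(0,1]$ such that
\begin{equation}\label{uslow}
u(t)\text{ is $(\eps,\tau)$-slow whenever }t\in J_j\text{ and }\tau N_j^2\le\delta(\eps).
\end{equation}

Suppose that $u$ is $(\eps/2,\ell)$-slow on a compact interval $I$. Its \emph{$(I,\ell)$-truncation} is the solution of
\[
\ii v_t=Hv+\chi(t)F(v),\qquad\chi(t)=\sigma\big(1-\operatorname{dist}(t,I)/\ell\big)_+,
\]
which equals $u$ on $I$. By (N1) and (L1), for small $\eps$ it is global, it is $(\eps,\ell)$-slow at all times, and $\|v\|_{6,\rr\setminus I}\lesssim1$. Put
\[
\beta=\sup_{|s|\le\ell}\ \lim_{t\to\infty}\|v(t+s)-v(t)\|_2^2\le4m_c .
\]

\begin{prop}\label{onestep}
There are $\theta,\eps\in(0,1)$, independent of $I$ and $\ell$, such that every such truncation satisfies
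\[
\mu_v(\theta\tau)\le\tfrac12\theta^{3/2}\big(\mu_v(\tau)+(\tau/\ell)^2+\beta\big),\qquad0<\tau\le\ell .
\]
\end{prop}

\begin{proof}
By scaling we take $\tau=1\le\ell$. Set
\[
\nu=\mu_v(1)+\ell^{-2}+\beta,\qquad g_s^2=d(v,v_s)+|\chi_s-\chi|^2|v|^6 .
\]
The function $\chi_s-\chi$ is bounded by $\min(1,|s|/\ell)$ and is supported in two intervals of length $\ell+|s|$. So \eqref{subadd} and \eqref{slow} give
\begin{equation}\label{gs}
\iint g_s^2\lesssim\jb{s}^2\nu .
\end{equation}
We shall prove that
\begin{equation}\label{claim}
\iint W_v(v_s-v)\lesssim(s^2+\eps^{4/3})\,\nu,\qquad0\le s\le1 .
\end{equation}
The proposition follows by choosing first $\theta$ and then $\eps$ small.

\textbf{Step I. The averaged solution.} Let $\phi$ be a real Schwartz function with $\int\phi=1$ and compactly supported Fourier transform. Put $w=\int\phi(s)v_s\,ds$. By \eqref{slow}, $\|w\|_{L^\infty_{t,x}}+\|w-v\|_{L^\infty_tL^2_x}\lesssim\eps$; in particular $w\ne0$. Since $\chi F(v)\in L^1_tL^2_x$, the equation shows that $w\in C^1(\rr,D(H))$ and
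\[
\ii w_t=Hw+\Big(\int\phi(s)\chi_s\,ds\Big)F(w)+\C,\qquad\C=\int\phi(s)\chi_s\big(F(v_s)-F(w)\big)ds .
\]
Let $F'$ be the real derivative of $F$. As $\int\phi(s)(v_s-w)\,ds=0$, we can write
\begin{align*}
\C={}&\chi\int\phi(s)\big[F(v_s)-F(w)-F'(w)(v_s-w)\big]ds\\
&+\int\phi(s)(\chi_s-\chi)\big(F(v_s)-F(w)\big)ds .
\end{align*}
After multiplication by $|w|$, the first integrand is $O(|\phi|\,d(v_s,w))$. The second is bounded by a multiple of
\[
|\phi|\big(d(v_s,w)+|\chi_s-\chi|^2(|v_s|+|w|)^6\big)\lesssim|\phi|\big(g_s^2+d(v,w)\big).
\]
Jensen's inequality for $W_v$ gives $d(v,w)\lesssim\int|\phi|\,d(v,v_s)\,ds$. With $D=\int|\phi(s)|g_s^2\,ds$, we conclude that
\begin{equation}\label{D}
|w||\C|+|v-w|^6\lesssim D,\qquad\iint D\lesssim\nu .
\end{equation}

\textbf{Step II. The weight.} Extend $|w|^2$, $|w_x|^2$, $D$ and the other scalar densities evenly in $x$, and extend $\mathcal J=2\Im(\bar w\cdot w_x)$ oddly. At the vertex $\bar w\cdot w_x=\jb{\Lambda w,w}\ge0$. Hence, in the sense of distributions on $\rr^2$,
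\begin{gather}
\partial_t|w|^2+\partial_x\mathcal J=2\Im(\bar w\cdot\C),\label{mass}\\
|w_x|^2\le\tfrac12\partial_x^2|w|^2+|w||w_t|+|w|^6+|w||\C| .\label{ell}
\end{gather}
Let $\Theta(t,x)=\jb{t}^{-2}\jb{x}^{-2}$, and define by convolution on $\rr^2$
\[
\rho=\Theta*|w|^2,\qquad e(t)=\int(\Theta*D)(t,x)\,dx .
\]
Then \eqref{w1} holds, and
\[
\rho\lesssim\eps^2,\qquad\Theta*D\lesssim e,\qquad\int e\lesssim\nu .
\]
Since $w$ has bounded time frequencies, both $w$ and $w_t$ are time convolutions of $w$ with Schwartz functions. Thus
\begin{equation}\label{band}
|w|^2+|w_t|^2\lesssim\int\jb{s}^{-4}|w_s|^2\,ds .
\end{equation}
It follows that $\Theta*|w_t|^2\lesssim\rho$. Convolving \eqref{ell} with $\Theta$ now gives
\begin{equation}\label{wx}
\Theta*|w_x|^2\lesssim\rho+\Theta*D .
\end{equation}
The function $\Theta*\mathcal J$ vanishes at $x=0$. So \eqref{mass} and \eqref{wx} show that $a=\int_0^x\rho$ satisfies $|a_t|\lesssim\Theta*|\mathcal J|+e\lesssim\rho+e$. This is \eqref{w2}. Let $\psi$ and $P$ be given by Lemma \ref{smooth}; they do not depend on $\eps$.

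By \eqref{band}, Sobolev's inequality on $[x,x+1]$ and \eqref{wx}, we have $|w|^2\lesssim\rho+\Theta*D$. As $|w|\lesssim1$, this implies $|w|\lesssim\rho^{1/2}+(\Theta*D)^{1/6}$. From now on fix $s\in[0,1]$, and put $y=(D+\Theta*D+g_s^2)^{1/6}$. By \eqref{gs} and \eqref{D},
\begin{equation}\label{y}
|v|+|v_s|\lesssim\rho^{1/2}+y,\qquad g_s\le y^3,\qquad\iint y^6\lesssim\nu .
\end{equation}

\textbf{Step III. Splitting the increment.} The function $z=v_s-v$ solves $\ii z_t=Hz+f$, where $|f|\lesssim(|v|+|v_s|)^2g_s$. In particular $|z||f|\lesssim g_s^2$. Integrating $\frac d{dt}\|z\|_2^2$ from $+\infty$, and recalling \eqref{slow}, we get
\begin{equation}\label{zmass}
\|z\|_{L^\infty_tL^2_x}^2\lesssim\min(\nu,\eps^2).
\end{equation}
Write $\psi(H)=\int\check\psi(r)U(r)\,dr$, with $\check\psi$ in the Schwartz class. Then $z=z^1+z^2+Pz$, where
\[
z^1=\int\check\psi(r)z_r\,dr,\qquad z^2=\int\check\psi(r)\big(U(r)z-z_r\big)dr .
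\]
We estimate $\iint W_v$ for each of the three terms.

First, $z^1=\int(\check\psi(r-s)-\check\psi(r))(v_r-v)\,dr$, and the kernel is $O(s\jb{r}^{-4})$. By Jensen's inequality and \eqref{gs},
\[
\iint W_v(z^1)\lesssim s^2\nu .
\]

Next, $U(r)z(t)-z(t+r)=\ii\int_t^{t+r}U(t+r-t')f(t')\,dt'$. For $j\in\mathbb Z$ let $I_{j,r}=[j-|r|,j+1+|r|]$. The $L^{6/5}\to L^6$ decay, the Hardy--Littlewood--Sobolev inequality and \eqref{slow} give
\[
\|U(r)z-z_r\|_{6,[j,j+1]}\lesssim\|f\|_{6/5,I_{j,r}}\lesssim\eps^2\jb{r}^{1/3}\|g_s\|_{2,I_{j,r}}.
\]
The numbers $\|g_s\|_{2,I_{j,r}}^2$ are $O(\jb r)$, and their sum over $j$ is $O(\jb r\nu)$. So the numbers $\|z^2\|^2_{6,[j,j+1]}$ are bounded, and their sum is $O(\eps^4\nu)$. H\"older's inequality on each unit interval yields
\[
\iint W_v(z^2)\lesssim\eps^4\nu .
\]

Finally, divide $\rr$ into $O(1+\nu/\eps^2)$ intervals $I_j$ such that $y_j:=\|y\|_{6,I_j}^6\le\eps^2$ and $\int_{I_j}e\le1$. By \eqref{y}, $|f|\lesssim\rho^{1/2}y^3+y^5$. Lemma \ref{smooth} gives
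\[
b_j:=\|Pz\|_{6,I_j}+\|\rho^{1/2}Pz\|_{2,I_j}\lesssim\|z\|_{L^\infty_tL^2_x}+y_j^{1/2}.
\]
By \eqref{zmass}, $b_j\lesssim\eps$ and $\sum_jb_j^2\lesssim\nu$. Since $|v|^4\lesssim\eps^2\rho+y^4$, we obtain
\[
\iint W_v(Pz)\lesssim\sum_j\big(\eps^2+y_j^{2/3}+b_j^4\big)b_j^2\lesssim\eps^{4/3}\nu .
\]
This proves \eqref{claim}.
\end{proof}

Fix $\theta$ and $\eps$ as in Proposition \ref{onestep}, and let $\delta=\delta(\eps/2)$. Put
\[
u^k=1_{[0,t_k]}u,\qquad\mu_k=\mu_{u^k},\qquad K_k=\sum_{j<k}N_j .
\]

\begin{cor}\label{LTS}
For all $k\ge1$ and $\tau>0$ we have $\mu_k(\tau)\lesssim1+\tau^{3/2}K_k$.
\end{cor}

\begin{proof}
Call $J_j$, $j<k$, bad if $\tau N_j^2>\delta$. As $N_j^3\le N_j$, the number $\mathcal N$ of bad intervals is $O(\tau^{3/2}K_k)$. The other intervals have length at least $\tau$. Their union has at most $\mathcal N+1$ components $I$. By \eqref{uslow}, each component has an $(I,\tau)$-truncation $v^I$.

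Let $0\le s\le\tau$. If $t$ and $t+s$ lie in the same $I$, the integrands defining $\mu_k$ and $\mu_{v^I}$ agree. For the other times we use $d(a,b)\lesssim|a|^6+|b|^6$. They involve only the bad intervals, the first and last $J_j$ in each $I$, and the part of $v^I$ outside $I$. Therefore
\begin{equation}\label{compare}
\Big|\mu_k(\tau')-\sum_I\mu_{v^I}(\tau')\Big|\lesssim1+\mathcal N,\qquad0<\tau'\le\tau .
\end{equation}
Proposition \ref{onestep} now gives
\[
\mu_k(\theta\tau)\le\tfrac12\theta^{3/2}\mu_k(\tau)+C(1+\tau^{3/2}K_k).
\]
For fixed $k$ the function $\mu_k$ is bounded. Iterating towards large $\tau$ proves the corollary.
\end{proof}

\subsection{Global well-posedness and scattering}
Let $\varphi\in C_c^\infty(0,1)$ be nonnegative with integral one. For small $\tau$ we now write
\[
w=\A_\tau u=\int\varphi(r)u_{\tau r}\,dr .
\]
Then $w\in C^1([0,\infty),D(H))$, $\|w\|_2^2\le m_c$, and
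\begin{equation}\label{weq}
\ii w_t=Hw+\sigma\A_\tau F(u)=Hw+\sigma F(w)+\C .
\end{equation}
By \eqref{slow} and \eqref{uslow}, $\|Hw\|_2\lesssim\tau^{-1}$, and $w\to u$ in $L^\infty_tL^2_x$ as $\tau\to0$. The Taylor expansion used for \eqref{D}, together with $(|a|+|b|)^3|a-b|^2\lesssim d(a,b)^{5/6}$, gives
\begin{equation}\label{C}
|w||\C|+|\C|^{6/5}+|\tau w_t|^6\lesssim\frac1\tau\int_0^\tau d(u,u_s)\,ds .
\end{equation}
We also need the following bound, which is proved after the theorems.

\begin{lem}\label{grad}
For $\tau$ small and all $k\ge2$,
\[
\|w_x\|_{6,[0,t_{k-1}]}\lesssim K_k^{1/6}+\tau^{-1/2}\mu_k(\tau)^{1/6}.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{t1}]
We exclude the solution of Corollary \ref{critical}.

\textbf{Step I. The case $\sum_jN_j<\infty$.} Let $v^k$ be the $([0,t_k],\delta)$-truncation of $u$. By Corollary \ref{LTS} and \eqref{compare}, $\mu_{v^k}(\delta)$ is bounded. Since $N_k\to0$, the function $u(t_k)$ is $(\eps_k,\delta)$-slow with $\eps_k\to0$. So the constant $\beta$ of $v^k$ tends to zero. By Proposition \ref{onestep}, $\mu^*=\limsup_k\mu_{v^k}$ satisfies
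\[
\mu^*(\theta\tau)\le\tfrac12\theta^{3/2}\big(\mu^*(\tau)+(\tau/\delta)^2\big),\qquad\tau\le\delta .
\]
Hence $\mu^*(\tau)\lesssim\tau^{3/2}$ along the sequence $\tau=\theta^l\delta$.

By \eqref{weq}, $\frac d{dt}E(w)=-\Re\jb{\C,w_t}$. Along the same sequence, \eqref{C} and H\"older's inequality give
\[
\int_0^\infty\Big|\frac d{dt}E(w)\Big|\,dt\lesssim\tau^{-1}\mu^*(\tau)\lesssim\tau^{1/2}.
\]
By \eqref{GN} and $m_c<M_*$, we have $E(w)\sim q(w)$. For fixed $\tau$, \eqref{slow} and \eqref{uslow} show that $w_t$ and $\A_\tau F(u)$ tend to zero in $L^2$ as $t\to\infty$. Hence $q(w(t))=\jb{Hw,w}\to0$. We conclude that $\|\partial_x\A_\tau u(0)\|_2^2\lesssim\tau^{1/2}$. Letting $\tau\to0$, we see that $u(0)$ is constant on each edge. Thus $u(0)=0$, which contradicts $m_c>0$.

\textbf{Step II. The case $\sum_jN_j=\infty$: a slowly varying scale.} For a large integer $p$ put
\[
\tilde N_j=\max_{\mathcal I\ni j}\ \min_{i\in\mathcal I}N_i ,
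\]
where $\mathcal I$ runs over the blocks of $p$ consecutive nonnegative integers. Then $c_pN_j\le\tilde N_j\le N_j$, so $\tilde K_k=\sum_{j<k}\tilde N_j\ge c_pK_k$. Each superlevel set of $\tilde N$ is a union of such blocks. Counting the endpoints of its components and integrating over the level, we get
\begin{equation}\label{TV}
\sum_{j<k-1}|\tilde N_{j+1}-\tilde N_j|\le2+2\tilde K_k/p .
\end{equation}
If $\tilde N_j>\tilde N_{j+1}$, an optimal block for $j$ ends at $j$. Shifting it by one shows that $\tilde N_{j+1}=N_{j+1}$. The opposite case is symmetric. So if $\tilde N_j\ne\tilde N_{j+1}$, both are comparable to $N_j$, uniformly in $p$.

For $R$ large, let $b(t)$ be affine on each $J_j$, with $b(t_j)=\tilde N_j/R$. With constants independent of $p$ and $R$,
\begin{equation}\label{b}
b\sim\tilde N_j/R\ \text{ on }J_j,\qquad\int_{J_j}\frac{|b'|^2}{b^3}\,dt\lesssim R\,|\tilde N_{j+1}-\tilde N_j| .
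\end{equation}

\textbf{Step III. The virial inequality.} Apply \eqref{mor} to $w$, with $a=\arctan(b(t)x)$. Put $\zeta=\jb{bx}^{-1}$ and $Z=\|\zeta w_x\|_2$. Then
\[
a_x=b\zeta^2,\qquad|a_{xxx}|\lesssim b^3,\qquad|a_t|\le\frac{|b'|}b\,\zeta,\qquad\big\|\zeta|w|^2\big\|_\infty\lesssim Z+b .
\]
For $t\in J_j$ and small $\tau$, precompactness shows that $w(t)$ has mass at least $m_c/2$ in a region $x\lesssim1/N_j$. The last inequality above then gives $Z\gtrsim N_j$ for large $R$. Precompactness also gives $\int(1-\zeta^4)|w|^2=o(1)$ as $R\to\infty$ and $\tau\to0$, uniformly in $t$ and $p$. When $\sigma=-1$, we apply \eqref{GN} to $\zeta w\in H^1_Y$ and find
\begin{align*}
\sum_l\int\zeta^2|w_l|^6&\le\|\zeta w\|_6^6+\big\|\zeta|w|^2\big\|_\infty^2\int(1-\zeta^4)|w|^2\\
&\le\big(3(m_c/M_*)^2+o(1)\big)Z^2 .
\end{align*}
When $\sigma=1$ this term has the good sign in \eqref{mor}. The vertex term is nonnegative in both cases. We can therefore fix $R$ so that, for all $p$, all small $\tau$ and $t\in J_j$,
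\begin{equation}\label{vir}
\mathcal M'\ge c\,bN_j^2-C\frac{|b'|^2}{b^3}-C\int|\C|\big(|w_x|+|w|\big)\,dx .
\end{equation}
Here we used Young's inequality for the term $|b'|Z/b$.

Integrate \eqref{vir} over $[0,t_{k-1}]$. We have $|\mathcal M|\lesssim\|w_x\|_2\lesssim\tau^{-1/2}$. By \eqref{C}, Lemma \ref{grad}, \eqref{TV} and \eqref{b},
\[
\frac{\tilde K_k}R\lesssim\tau^{-1/2}+R\Big(1+\frac{\tilde K_k}p\Big)+\mu_k(\tau)^{5/6}K_k^{1/6}+\tau^{-1/2}\mu_k(\tau).
\]
Fix $p$ much larger than $R^2$ and absorb the term $R\tilde K_k/p$. Divide by $K_k$ and let $k\to\infty$. Corollary \ref{LTS} gives
\[
c_p/R\lesssim\tau^{5/4}+\tau ,
\]
which is false for small $\tau$.

This proves \eqref{goal}. The continuation criterion gives global existence. Estimate \eqref{bound} follows by cutting $I$ into at most $1+\gamma|I|$ intervals $I'$ with $\gamma|I'|\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
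Since $\gamma=0$, we have $F(u)\in L^{6/5}(\rr\times\G)$. By (L1), $U(-t)u(t)$ is Cauchy in $L^2$ as $t\to\pm\infty$. Conversely, given $u_+$, the equation
\[
u(t)=U(t)u_++\ii\sigma\int_t^\infty U(t-s)F(u(s))\,ds
\]
has a unique solution in $L^6([T,\infty)\times\G)$ for $T$ large, by contraction. Its mass is $\|u_+\|_2^2$, so it is global by Theorem \ref{t1}. The same argument applies to $u_-$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{grad}]
For $h\in H^2(\G)$ and $\lambda>0$,
\[
h'(x)=\frac{h(x+\lambda)-h(x)}\lambda-\int_0^\lambda\Big(1-\frac y\lambda\Big)h''(x+y)\,dy .
\]
Apply this with $\lambda=\sqrt\varsigma$ to $h=\int\varphi_1(r)u_{\varsigma r}\,dr$, where $\varsigma>0$ and $\varphi_1\in C_c^\infty(0,2)$. The equation for $h$ and Young's inequality give
\begin{equation}\label{hx}
\|h_x\|_6\lesssim\varsigma^{-1/2}\big(\|h\|_6+\|\varsigma h_t\|_6\big)+\varsigma^{1/6}\Big\|\int\varphi_1(r)F(u_{\varsigma r})\,dr\Big\|_{6/5}.
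\end{equation}
Choose $c_0>0$ such that $2c_0|J_j|\le|J_{j+1}|$ for all $j$. Let $t\in J_j$ with $j\le k-2$, and let $\varsigma\le c_0|J_j|$. Then $[t,t+2\varsigma]\subset J_j\cup J_{j+1}$, so the mean of $\|u\|_6^6$ over this interval is $O(1/\varsigma)$. By \eqref{hx}, $\|h_x(t)\|_6\lesssim\varsigma^{-2/3}$.

If $\int\varphi_1=0$, we may first subtract from $u$ and $F(u)$ their means over $[t,t+2\varsigma]$. H\"older's inequality then gives $\|h_x(t)\|_6\lesssim\varsigma^{-1/2}X_\varsigma(t)$, where
\[
X_\varsigma(t)^6=\varsigma^{-2}\int_0^{2\varsigma}\!\int_0^{2\varsigma}\|u^k(t+s)-u^k(t+s')\|_6^6\,ds\,ds' .
\]

Let $\tau\le c_0$ and $\tau_l=2^l\tau$. Let $l_j$ be the last index with $\tau_l\le c_0|J_j|$. On $J_j$ we write $w=\A_{\tau_{l_j}}u+\sum_{l<l_j}(\A_{\tau_l}-\A_{2\tau_l})u$, and obtain
\[
\|w_x(t)\|_6\lesssim N_j^{4/3}+\sum_{l\ge0}\tau_l^{-1/2}X_{\tau_l}(t).
\]
Now $\sum_{j<k}|J_j|N_j^8\le K_k$, and $\int X_{\tau_l}^6\,dt\lesssim4^l\mu_k(\tau)$ by \eqref{subadd}. The lemma follows, since $\sum_l2^{-l/2}2^{l/3}<\infty$.
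\end{proof}

\subsection{The mass threshold}

\begin{proof}[Proof of Theorem \ref{t3}]
\textbf{Step I. The value of $M(Y)$.} The analogue of \eqref{GN} on the line has critical mass $M_\rr$ \cite{W}. Testing with functions supported inside one edge gives $M(Y)\le M_\rr$. Even reflection of each component gives $M(Y)\ge M_\rr/2$.

Let $r\ge0$ belong to $H^1(0,\infty)$, put $\alpha(x)=\frac2{\sqrt3}\int_x^\infty r^2$, and assume $0<\alpha(0)<\pi$. Differentiating $r^4\cot\alpha$ gives
\[
\int\Big(r'^2-\frac{r^6}3\Big)=\frac{r(0)^4\cot\alpha(0)}{2\sqrt3}+\int_{\{\alpha>0\}}\Big(r'+\frac{r^3\cot\alpha}{\sqrt3}\Big)^2 .
\]
There is no other boundary term, because $r(x)^4\le4\int_x^\infty r^2\int_x^\infty r'^2$. For any $r(0)>0$ and $\alpha(0)\in(0,\pi)$, the last integral vanishes for the solution of $r^2=\mathrm{const}\cdot\sin\alpha$.

Apply this to $r=|f_l|$ on each edge. We see that $M(Y)<M_\rr$ if and only if there are $y\in Y$ and angles $\alpha_l>0$, indexed by the $l$ with $y_l\neq0$, such that
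\[
\sum_l\alpha_l<\pi,\qquad\sum_l|y_l|^4\cot\alpha_l<0 .
\]
In that case exactly one angle, say $\alpha_1$, exceeds $\pi/2$. Then $\sum_{l>1}\tan\alpha_l\le\tan(\pi-\alpha_1)$, and the Cauchy--Schwarz inequality gives
\[
\Big(\sum_{l>1}|y_l|^2\Big)^2\le\tan(\pi-\alpha_1)\sum_{l>1}|y_l|^4\cot\alpha_l<|y_1|^4 .
\]
Conversely, if $\sum_{l>1}|y_l|^2<|y_1|^2$, we can take $\alpha_1=\pi-s|y_1|^2$ and $\alpha_l=s|y_l|^2$ for $l>1$, with $s>0$ small. Since $\Pi_{ll}=\max\{|y_l|^2:y\in Y,\ |y|\le1\}$, part (i) follows.

\textbf{Step II. Blow-up for $H\ge0$.} Let $m>M(Y)$. There is $f\in H^1_Y$ of mass less than $m$ with $\|f'\|_2^2<\frac13\|f\|_6^6$. For large $\lambda$ the function $\lambda^{1/2}f(\lambda x)$ has negative energy, since the vertex term is only $O(\lambda)$. By density we find a compactly supported $u_0\in D(H)$ of mass less than $m$ with $E(u_0)<0$. Suppose that the solution $u$ is global.

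We first check its regularity. The function $U(t)u_0$ is bounded in $L^{10}$. So $r=u-U(t)u_0$ satisfies $\|r\|_{S([0,s])}\le Cs+C\|r\|_{S([0,s])}^5$, and hence $\|u(s)-u_0\|_2=O(s)$. By Lipschitz dependence on the data, $\|u_s-u\|_{S(I)}=O(s)$ on each bounded $I$. Thus, locally in time, $u_t\in L^\infty_tL^2_x\cap L^5_tL^{10}_x$. It follows that $u\in C_tL^{10}_x$ and $Hu=\ii u_t+F(u)\in L^\infty_tL^2_x$.

This regularity justifies conservation of energy and \eqref{mor}. Truncating the weights $x$ and $x^2$ in the usual way, we obtain
\[
\frac{d^2}{dt^2}\|xu\|_2^2=16E(u_0)-4\jb{\Lambda u(t,0),u(t,0)}\le16E(u_0)<0 .
\]
This cannot hold for all times, so $u$ blows up.

\textbf{Step III. General $\Lambda$.} Suppose that the conclusion of Theorem \ref{t1} holds for $(Y,\Lambda)$ and some $m>M(Y)$. By scaling, the solutions of mass at most $m$ for $H_k=(Y,\Lambda/k)$ are uniformly bounded in $L^6$ on time intervals of length $k$. Now $H_k\to(Y,0)$. By Lemma \ref{frames}(i) in the vertex frame, which involves no restriction on the mass, and by (N2), the same bound holds for $(Y,0)$ on every compact subinterval of the lifespan. This contradicts Step II.
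\end{proof}

\end{document}
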